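# Strongly local flows and cuts in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve minimum-cost flow with separable convex costs in a directed graph, exactly and deterministically, in time almost linear in the volume of the support of the least dual solution. This volume can be far smaller than the graph. We deduce almost-linear local algorithms for exact maximum flow, for weighted directed cut detection, and for $p$-norm flow diffusion. Up to subpolynomial factors, this answers questions of Nanongkai, Saranurak and Yingchareonthawornchai (2019) and of Chen, Peng and Wang (2021). The algorithm follows the parametric scheme of Niño-Mora's fast-pivoting algorithm for the Gittins index. A new subsidy argument lets it make many pivots at once.

## 1. Introduction

### 1.1 The problem

Let $G=(V,E)$ be a directed multigraph. Put $d_v=1+\operatorname{outdeg}(v)$ and $\operatorname{vol}(S)=\sum_{v\in S}d_v$. For an arc $e=(u,v)$ write $\nabla_e x=x_u-x_v$. Write $\operatorname{div}f$ for outflow minus inflow, $z^+=\max(z,0)$, and $\wedge,\vee$ for coordinatewise minimum and maximum.

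Each vertex has an integer $b_v$. It supplies $b_v$ units if $b_v>0$, and otherwise can absorb up to $-b_v$ units. Each arc has an integer capacity $u_e$. Its $i$-th unit of flow has integer cost $c_e(i)$, where $1\le c_e(1)\le\dots\le c_e(u_e)$. The problem is
$$\text{minimize the cost of } f\quad\text{subject to}\quad 0\le f\le u,\qquad \operatorname{div}f\ge b. \tag{P}$$
We assume it is feasible. Its linear-programming dual is to maximize, over $x\ge0$,
$$J(x)=b^\top x-\sum_e\psi_e(\nabla_e x),\qquad \psi_e(z)=\sum_{i=1}^{u_e}(z-c_e(i))^+ .$$

The dual has a least maximizer $x^*$ (Lemma 6). Put
$$S^*=\operatorname{supp}x^*,\qquad k=\operatorname{vol}(S^*).$$
By complementary slackness, every optimal flow saturates every vertex of $S^*$. So $k$ is at most the volume of the region that the flow fills.

A *local* algorithm is given the list $R=\{v:b_v>0\}$, assumed nonempty. It may query $b_v$, $d_v$, the $i$-th arc leaving $v$, $u_e$ and $c_e(i)$. It is also given an integer $W\ge2$ that bounds $k$ and the absolute values of all these numbers. Only $\log W$ enters the running time, so a crude bound suffices.

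### 1.2 New results

All algorithms below are deterministic.

**Theorem 1.** A local algorithm computes $x^*$ and an optimal flow for (P) in time $k^{1+o(1)}\operatorname{polylog}W$.

**Corollary 2 (local maximum flow).** Suppose we are given integer arc capacities, integer source masses $s_v\ge0$ with the nonzero ones listed, and integer sink capacities $t_v\ge\eta d_v$ for a given $\eta>0$. Put $K=|\operatorname{supp}s|+\|s\|_1/\eta$. An exact maximum flow and a minimum cut can be computed in time $K^{1+o(1)}\operatorname{polylog}W$.

For the next result, either the arcs or the vertices have positive integer weights. Accordingly, $\partial(L)$ is the weight of the arcs leaving $L$, or of the out-neighbours of $L$ outside $L$.

**Corollary 3 (local cuts).** Given a vertex $v_0$ and positive integers $k,\lambda,1/\epsilon$, in time $(k/\epsilon)^{1+o(1)}\operatorname{polylog}(\lambda W)$ we can do one of the following:

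- find $L\ni v_0$ with $\partial(L)\le(1+\epsilon)\lambda$ and $\operatorname{vol}(L)\le 6k/\epsilon$; or
- certify that no $L\ni v_0$ has $\partial(L)\le\lambda$ and $\operatorname{vol}(L)\le k$.

Taking $\epsilon=1/(\lambda+1)$ gives the exact version, with $\partial(L)\le\lambda$, in time $(k\lambda)^{1+o(1)}\operatorname{polylog}W$.

**Corollary 4 (flow diffusion).** Fix a rational $p>1$ and put $q=p/(p-1)$. Take an undirected graph with integer weights $w_e\ge1$, and an integer vector $b$ with nonpositive sum on each component. Let $x^\circ$ be the least maximizer over $x\ge0$ of the dual $p$-norm flow diffusion objective
$$D(x)=b^\top x-\frac1q\sum_{e=uv}w_e|x_u-x_v|^q .$$
Let $k=\operatorname{vol}(\operatorname{supp}x^\circ)$, and let $W$ bound $k$ and the input numbers. In time $k^{1+o(1)}\operatorname{polylog}(W/\epsilon)$, a local algorithm finds $x$ with $0\le x\le x^\circ$ and $D(x)\ge D(x^\circ)-\epsilon$.

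The same holds for $b^\top x-\frac12x^\top Qx$ when $Q$ is an integer SDDM matrix (symmetric, positive definite and diagonally dominant, with nonpositive off-diagonal entries).

The last case includes $\ell_1$-regularized PageRank and discounted optimal stopping of reversible Markov chains.

### 1.3 Previous results

Minimum-cost flow can be solved in time almost linear in the size of the whole graph [2, 3]. The best local bounds I know of are as follows.

**Local maximum flow.** Orecchia and Zhu [5] localized the Goldberg–Rao algorithm. They obtained $\tilde O(K^{3/2})$ time for the exact problem arising in cut improvement. Their approximate algorithm takes $\tilde O(K/\varphi)$ time, where $\varphi$ is a conductance parameter. Corollary 2 is exact and has exponent $1+o(1)$.

**Local cuts.** For unit weights, Nanongkai, Saranurak and Yingchareonthawornchai [6] solved the exact vertex version, called LocalVC, deterministically in $\tilde O(k^{3/2}\lambda)$ time. Their first open problem asks for $O(k\lambda)$, and they note that their algorithm does not extend to weights. Forster et al. [7] gave randomized unit-weight algorithms with time $O(k\lambda^2)$ for the exact version and $O(k\lambda/\epsilon)$ for the approximate one. Corollary 3 replaces a factor $\lambda$ in both by a subpolynomial factor, is deterministic, and allows weights.

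**Flow diffusion.** Fountoulakis, Wang and Yang [8] introduced $p$-norm flow diffusion. Their local algorithm has a running time cubic in the volume already for $p=2$ (see [9]). Chen, Peng and Wang [9] gave a global nearly linear algorithm for $p=2$. They asked for efficient algorithms for general $p$, and for strongly local algorithms "with nearly linear dependence on the output cluster size".

**PageRank.** This quadratic case advanced in 2026. For accuracy $\rho$ and teleportation parameter $\alpha$, the papers [10, 11, 12] reach $\tilde O(\min\{\rho^{-2},\rho^{-1}\alpha^{-1/2}\})$. Li, Xu, Yang and Zhou [13] then obtained expected time $\rho^{-1-o(1)}$ for approximate PageRank on unweighted undirected graphs, assuming idealized SDDM solves. That exponent is theirs. For $p=2$, Corollary 4 adds determinism, weights, general $b$, and dependence on the actual support volume. The results for $p\ne2$ and for directed capacitated graphs lie outside their linear setting.

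Our bounds are almost linear rather than nearly linear, so the questions of [6, 9] are answered up to subpolynomial factors. Removing that factor from Theorem 1 would give a nearly linear algorithm for general minimum-cost flow.

### 1.4 Method

Niño-Mora [1], building on Gittins–Jones calibration and Kallenberg's parametric linear program, solves optimal stopping by lowering a continuation charge $\nu$. The optimal continuation sets are nested, and only the tableau columns of the current set are kept. He also removes terminal rewards by absorbing them into the running rewards.

We apply this scheme to
$$J_\nu(x)=J(x)-\nu\, d^\top x .$$
The support of a maximizer plays the role of the continuation set, and it stays inside $S^*$. The current solution plays the role of the terminal reward.

Adding one vertex at a time and re-solving would take quadratic time. We instead halve $\nu$ and find the entering vertices together. To do so, we run a barrier method and read a vertex's adjacency list once the vertex absorbs enough flow. The difficulty is that the flow may later withdraw, so the same mass could cause many lists to be read. We therefore pay a small *subsidy* for flow that stays at a newly opened vertex. Each opening then lowers a potential of bounded range, which bounds the explored volume.

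The subsidy is similar in spirit to the bidding increment of the auction algorithm [14]. The descent analysis adapts the $\ell_1$ interior-point method of [2, 15]. We also use translation supermodularity [16], and iterative refinement with geometrically spaced breakpoints [9, 17].

## 2. Two cited tools

**Fact A** [3]. Minimum-cost flow with $m$ arcs and integer data bounded by $Z\ge 2$ can be solved exactly and deterministically in time $m^{1+o(1)}\log^2Z$.

Integral optimal potentials follow from one more call. In the optimal residual graph, join a new root to every vertex at cost zero, and send one unit from the root to each vertex at minimum cost. The arcs used lie on shortest paths and reach every vertex, so a graph search gives all distances.

Thus Fact A also solves the dual form: maximize $r^\top y-\sum_a w_a(\nabla_a y-c_a)^+$, with $w\ge0$ and $c$ integral, under integer bounds on $y$. The maximizer found is integral.

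For lengths $\ell$, write $\|\Delta\|_\ell=\sum_a\ell_a|\Delta_a|$. A *circulation* is a real vector on the arcs with zero divergence. It need not satisfy sign or capacity constraints.

**Fact B** (the min-ratio cycle solver of [4], with its parameters fixed). Let $M$ bound the numbers of vertices and arcs. There is $\kappa=M^{-o(1)}\le1$ such that the following holds with $\varepsilon=\kappa/100$. A deterministic data structure maintains a circulation $f$, lengths $\bar\ell>0$ and gradients $\bar g$, where lengths and gradients are polynomially bounded multiples of $M^{-O(1)}$. It supports three operations.

- *Insert* an arc with zero flow.
- *Step.* The structure either certifies that $\bar g^\top\Delta\ge-\frac14\|\Delta\|_{\bar\ell}$ for all circulations $\Delta$, or adds to $f$ a circulation $\Delta$ with $\bar g^\top\Delta=-\kappa\varepsilon$ and $\|\Delta\|_{\bar\ell}\le\varepsilon$. In the second case it reports some arcs with their flows. These include every arc whose flow has moved by more than $\varepsilon/\bar\ell_a$ since it was inserted or last reported.
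- *Update* the length and gradient of an arc just reported.

Initialization, $t\le M^{O(1)}$ operations, and reading the final flow take total time $(M+t)M^{o(1)}$.

We count arithmetic operations as in [4]. New vertices are taken from a preallocated pool.

## 3. Exploration with subsidies

**Lemma 5.** Let $K\ge2$ and $P\ge1$ be integers. Let $A$ be a set of arcs on $V$, and let
$$H(y)=r^\top y-\sum_{a\in A}w_a(\nabla_a y-c_a)^+,\qquad w_a,c_a\ge0,\qquad \mu:=\|r^+\|_1\le K .$$
Suppose we are given the vertices with $r_v>0$, at most $K$ of them, and a set $A_0\subseteq A$ of at most $PK$ arcs. Suppose that for any $v$ we can query $r_v$ and $d_v$, and can list the arcs of $A\setminus A_0$ leaving $v$, at most $Pd_v$ of them. Define
$$\omega(U)=\max\{H(y)-d^\top y:\ y\in[0,1]^V,\ \operatorname{supp}y\subseteq U\}-\mu .$$
Then $(PK)^{1+o(1)}$ operations suffice to find $U$ with $\operatorname{vol}(U)=O(K\log K)$ and $\omega(U)\ge\omega(V)-1/8$.

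The rest of this section proves the lemma.

### 3.1 The network

Discard arcs with $c_a>1$, since they contribute nothing on $[0,1]^V$. We grow a set $U$ of *open* vertices, initially empty. The other vertices are *closed*.

The current network contains $A_0$ and all arcs of $A$ with an open tail, with costs $c_a$ and capacities $w_a$. A vertex is *seen* if $r_v>0$ or it is an endpoint of one of these arcs. Add a root $o$ and, for each seen vertex $v$:

- a *source arc* $o\to v$ of cost $-1$ and capacity $r_v$, if $r_v>0$;
- an arc $v\to o$ of cost $0$ and capacity $-r_v$, if $r_v<0$;
- a *probe* $v\to o$ of cost $0$, with capacity $d_v$ if $v$ is open and $\infty$ otherwise.

Finally, truncate every capacity at $K$ and call the result $u_a$. For a circulation $f$ put
$$\operatorname{viol}(f)=\sum_a\operatorname{dist}(f_a,[0,u_a]).$$
Call $f$ *admissible* if the probe of each closed vertex $v$ carries at most $d_v$. We need two facts:
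$$c^\top f+2\operatorname{viol}(f)\ge\omega(V)\quad\text{for every admissible } f, \tag{1}$$
$$c^\top f^*\le\omega(U)\quad\text{for some circulation } f^* \text{ with } 0\le f^*\le u. \tag{2}$$

For (1), take $y\in[0,1]^V$ and set $y_o=0$. Then $c^\top f=\sum_a(c_a-\nabla_a y)f_a$. The probe of a closed vertex $v$ contributes at least $-d_vy_v$. Every other arc contributes at least
$$-u_a(\nabla_a y-c_a)^+-2\operatorname{dist}(f_a,[0,u_a]).$$
For a source arc the first term equals $r_vy_v-r_v$. Summing gives $c^\top f+2\operatorname{viol}(f)\ge H(y)-d^\top y-\mu$. Missing arcs and truncated capacities only help, because the terms they remove are nonpositive. In particular, (1) also holds when a vertex has just been opened and its outgoing arcs have not yet been inserted.

For (2), first use the untruncated capacities. By duality, the minimum cost equals $-\sum_a u_a(\nabla_a y-c_a)^+$, summed over the arcs of finite capacity, for some $y$ with $y_o=0$ and $y\le0$ on closed vertices. Clipping $y$ to $[0,1]$ increases none of the terms $(\nabla_a y-c_a)^+$. The clipped vector is supported on $U$, so missing arcs contribute zero to $H$. Hence the minimum cost is at most $\omega(U)$.

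Cycles avoiding $o$ have nonnegative cost and can be removed from an optimal circulation. Every arc then carries at most $\mu\le K$, which proves (2).

### 3.2 Stages and the potential

A stage with parameter $\Gamma$ starts from an admissible circulation satisfying
$$c^\top f+8\operatorname{viol}(f)\le\omega(U)+\Gamma. \tag{3}$$
We will show that it opens volume at most $384K$, and ends with an admissible circulation satisfying (3) for $\Gamma/2$.

Initially $f=0$ and $\Gamma=K$, which is valid because $\omega(\emptyset)=-\mu$. After $n_0=\lceil\log_2 8K\rceil$ stages, (1) and (3) give $\omega(V)\le\omega(U)+1/8$. Every stage has $1/8<\Gamma\le K$.

While $\operatorname{vol}(U)\le384Kn_0$, the network has at most $385PKn_0$ arcs from $A$. It therefore has at most $M:=2000PKn_0$ arcs in all, and at most $M$ vertices.

Fix a stage and put $\delta=\Gamma/(24K)$. Choose $\tau=\Theta(\Gamma/(M\log M))$ so that
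$$\tau\le\zeta:=\tau\ln(4+32K/\tau)\le\frac{\Gamma}{72M}.$$
Define a logarithmic barrier, continued linearly below zero:
$$\pi(s)=\begin{cases}-\tau\ln(1+8s/\tau),&s\ge0,\\-8s,&s\le0.\end{cases}$$
Then $\pi'(s)=-\tau/\rho(s)$, where $\rho(s)=s^++\tau/8$.

For $0\le u\le K$ and $z=\operatorname{dist}(f,[0,u])$ we have
$$6z-2\zeta\le\pi(f)+\pi(u-f)\le8z. \tag{4}$$
If $z=0$, both terms lie in $[-\zeta,0]$. Otherwise the sum equals $8z-\tau\ln(1+8(u+z)/\tau)$. The lower bound then follows from $\ln(1+s+t)\le\ln(1+s)+\ln4+t/4$ for $s,t\ge0$.

Let $\tilde c$ equal $c$, except that **the probes of vertices opened during this stage have cost $-\delta$**. This is the subsidy. By conservation at $o$, any set of arcs entering $o$ carries total flow at most $K+\operatorname{viol}(f)$. Therefore
$$\tilde c^\top f\ge c^\top f-\Gamma/24-\operatorname{viol}(f). \tag{5}$$

The potential is
$$\Psi=\tilde c^\top f+\sum_a\big[\pi(f_a)+\pi(u_a-f_a)\big].$$
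By (3) and (4), it starts at a value at most $\omega(V)+\Gamma$. While $f$ is admissible and there are at most $M$ arcs, (1), (4) and (5) give
$$\Psi\ge\omega(V)-\Gamma+3\operatorname{viol}(f). \tag{6}$$

### 3.3 The procedure

Define lengths and gradients by
$$\ell_a=\frac1{\rho(f_a)}+\frac1{\rho(u_a-f_a)},\qquad g_a=\frac1\tau\frac{\partial\Psi}{\partial f_a}=\frac{\tilde c_a}\tau-\frac1{\rho(f_a)}+\frac1{\rho(u_a-f_a)} .$$

To *refresh* an arc $a$, do the following.

1. Record $\bar f_a=f_a$.
2. If $a$ is the probe of a closed vertex $v$ and $f_a\ge d_v/4$, open $v$. First change the probe's cost and capacity. Then insert the new network arcs, with zero flow and refreshed values.
3. Store $\ell_a,g_a$ as $\bar\ell_a,\bar g_a$, with rounding error at most $\varepsilon\ell_a$.

The stage first refreshes every arc and initializes Fact B. It then calls Step until it obtains a certificate. A reported arc is refreshed if $\bar\ell_a|f_a-\bar f_a|\ge\varepsilon$.

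### 3.4 Analysis

We prove the following claims together, by induction over the operations of the stage.

**The stored values are accurate.** Between steps $\bar\ell_a|f_a-\bar f_a|\le2\varepsilon$, and along a step this quantity is at most $3\varepsilon$. The function $\rho$ is 1-Lipschitz. So $\rho(f_a)$ and $\rho(u_a-f_a)$ stay within a factor $1\pm4\varepsilon$ of their values at $\bar f_a$. Allowing for rounding,
$$|g_a-\bar g_a|\le10\varepsilon\bar\ell_a,\qquad|\ell_a-\bar\ell_a|\le10\varepsilon\bar\ell_a. \tag{7}$$

**The circulation stays admissible.** The probe of a closed vertex $v$ has $\bar f_a<d_v/4$. Since $\tau\le1$, we get $f_a\le\bar f_a+4\varepsilon\rho(\bar f_a)\le d_v$.

**Steps lower $\Psi$.** By (7), everywhere along a step we have $g^\top\Delta\le-\kappa\varepsilon+10\varepsilon^2\le-\kappa\varepsilon/2$. So a step lowers $\Psi$ by at least $\tau\kappa\varepsilon/2$.

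**Openings lower $\Psi$.** When $v$ is opened, its probe carries between $d_v/4$ and $d_v$. The subsidy lowers $\Psi$ by at least $\delta d_v/4$. If the capacity changes, then $u_a-f_a$ lies in $[0,K]$ both before and after. That change raises $\Psi$ by at most $\zeta\le\delta/8$. So the net decrease is at least $\delta d_v/8$. Inserting an arc with zero flow adds $\pi(0)+\pi(u_a)\le0$.

**Little volume is opened.** By (6), $\Psi$ falls by at most $2\Gamma$ during the stage. So the opened volume is at most $16\Gamma/\delta=384K$. This bound counts $v$ before its outgoing arcs are inserted. Hence those insertions keep the network within $M$ arcs.

**The numbers are polynomially bounded.** By (6), $\operatorname{viol}(f)\le\Gamma\le K$. Thus every value of $\rho$ lies between $\tau/8$ and $O(K)$, as Fact B requires.

This completes the induction. There are at most $4\Gamma/(\tau\kappa\varepsilon)=M^{1+o(1)}$ steps. Each refresh of a reported arc needs weighted movement at least $\varepsilon$, and each step supplies at most $\varepsilon$. So there are no more such refreshes than steps, and the stage takes time $M^{1+o(1)}$.

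It remains to prove (3) for $\Gamma/2$. The final certificate and (7) give $g^\top\Delta+\frac12\|\Delta\|_\ell\ge0$ for every circulation $\Delta$. Take $\Delta=f^*-f$, with $f^*$ from (2) for the final set $U$. Each arc has two *slacks* $s\in\{f_a,u_a-f_a\}$, with corresponding slacks $s^*\ge0$ at $f^*$. Multiplying the inequality by $\tau$ gives
$$0\le\tilde c^\top(f^*-f)+\sum_{\text{slacks}}\frac{\tau}{\rho(s)}\Big(s-s^*+\tfrac12|s-s^*|\Big).$$
A term with $s\ge0$ is at most $3\tau/2$. A term with $s<0$ equals $-4(s^*-s)\le-4|s|$. Therefore
$$\tilde c^\top f+4\operatorname{viol}(f)\le\tilde c^\top f^*+3\tau M\le\omega(U)+\Gamma/24 .$$
By (5),
$$c^\top f+3\operatorname{viol}(f)\le\omega(U)+\Gamma/12 .$$
Subtracting (1) and using $\omega(U)\le\omega(V)$ gives $\operatorname{viol}(f)\le\Gamma/12$. Hence $c^\top f+8\operatorname{viol}(f)\le\omega(U)+\Gamma/2$. This proves Lemma 5. ∎

## 4. The parametric algorithm

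For $\nu\ge0$, let $\operatorname{val}(U,\nu)$ be the maximum of $J_\nu$ over nonnegative vectors supported on $U$. Call a vector attaining it *$(U,\nu)$-optimal*. Put
$$\operatorname{gap}(U,\nu)=\operatorname{val}(V,\nu)-\operatorname{val}(U,\nu),\qquad X=W^2 .$$
The gap is nonincreasing in $U$. All charges used by the algorithm are dyadic rationals with $O(\log W)$ bits.

### 4.1 Structure of the optima

**Lemma 6.**

(a) For $x,z\ge0$ and a scalar $\alpha\ge0$,
$$J_\nu(x)+J_\nu(z)\le J_\nu\big((x-\alpha\mathbf 1)\vee z\big)+J_\nu\big(x\wedge(z+\alpha\mathbf 1)\big).$$

(b) $J$ has a least maximizer $x^*$. It is integral, $\|x^*\|_\infty\le X$, and $R\subseteq S^*$.

(c) For $x\ge0$ we have $J_\nu(x\wedge x^*)\ge J_\nu(x)$. If $\nu>0$, every $(U,\nu)$-optimal vector is at most $x^*$. The value $\operatorname{val}(U,\nu)$ lies in $[0,W^4]$ and is attained at an integer vector.

(d) Let $x$ be $(U,\nu)$-optimal and let $\eta>0$. There is $y$ with $0\le y\le x^*$ and
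$$\operatorname{gap}(U,\nu+\eta)+\eta\, d^\top y\le J_\nu(x+y)-J_\nu(x)\le\operatorname{gap}(U,\nu).$$
In particular, the gap is nonincreasing in $\nu$.

*Proof.* (a) Put $w=(x-z-\alpha\mathbf 1)^+$. The two new vectors are $z+w$ and $x-w$. On each arc, $\nabla_e w$ lies between $0$ and $\nabla_e(x-z)$. So the two new values of $\nabla_e$ lie between the old ones and have the same sum. Now use convexity of $\psi_e$.

(b) By (a) with $\alpha=0$, the maximizers are closed under $\wedge$. A maximizer with the smallest coordinate sum is therefore least.

Let $\xi$ be uniform in $[0,1)$. Each $\psi_e$ is affine between consecutive integers, so
$$\mathbb E\,J_\nu(\lfloor x+\xi\mathbf 1\rfloor)=J_\nu(x).$$
This rounding does not enlarge the support. Hence if $x$ is $(U,\nu)$-optimal, so is $\lfloor x\rfloor$, which occurs with positive probability. In particular $x^*$ is integral.

Suppose two consecutive values in $\{0\}\cup\{x^*_v:v\in V\}$ differ by more than $W$. Let $Z$ be the set of vertices above this interval. Then $J(x^*+t\mathbf 1_Z)$ is affine for small $|t|$, and so constant. This contradicts leastness. Thus $\|x^*\|_\infty\le|S^*|W\le X$.

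If $b_v>0$ and $x^*_v=0$, raising $x^*_v$ to $1$ increases $J$, because $\psi_e$ vanishes on $(-\infty,1]$. So $R\subseteq S^*$.

(c) By (a), $J(x\wedge x^*)\ge J(x)+J(x^*)-J(x\vee x^*)\ge J(x)$. Passing to $x\wedge x^*$ does not raise the charge, and lowers it if $\nu>0$ and $x\not\le x^*$. So the maximum is attained below $x^*$, and is at most $|R|WX\le W^4$. Integrality was shown in (b).

(d) Let $z$ be $(V,\nu+\eta)$-optimal and put $y=(z-x)^+$, so $y\le x^*$. By (a),
$$J_{\nu+\eta}(x+y)-J_{\nu+\eta}(x)\ge J_{\nu+\eta}(z)-J_{\nu+\eta}(x\wedge z)\ge\operatorname{gap}(U,\nu+\eta).$$
This is the first inequality. The second holds by definition. ∎

### 4.2 Absorbing the current solution into the rewards

Let $\phi_e(j)=|\{i:c_e(i)<j\}|$, the slope of $\psi_e$ on $[j-1,j]$. It can be computed by binary search. For an integral $x\ge0$, call $f$ *tight at $x$* if
$$\phi_e(\nabla_e x)\le f_e\le\phi_e(\nabla_e x+1)\quad\text{for all }e .$$
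Since $\phi_e(1)=0$, a tight flow vanishes on arcs whose tail is outside $\operatorname{supp}x$.

For a tight $f$, define
$$r=b-\nu d-\operatorname{div}f,\qquad \tilde\psi_e(z)=\psi_e(\nabla_e x+z)-\psi_e(\nabla_e x)-f_ez .$$
Each $\tilde\psi_e$ is convex, nonnegative and zero at $0$, and
$$F(y):=J_\nu(x+y)-J_\nu(x)=r^\top y-\sum_e\tilde\psi_e(\nabla_e y). \tag{8}$$
This is the counterpart of the terminal-reward elimination in [1, Lemma 2.1].

We now reduce each $\tilde\psi_e$ to few pieces. Let $I=\lceil\log_2 2X\rceil$. Consider the intervals $[0,1],[1,2],[2,4],\dots,[2^{I-1},2^I]$ and their negatives. Define a continuous $\hat\psi_e$ with $\hat\psi_e(0)=0$ by giving it, on each interval, the slope that $\tilde\psi_e$ has just inside the end farther from $0$. Extend the two outermost pieces linearly.

By convexity, $|\tilde\psi_e'(z)|\le|\hat\psi_e'(z)|\le|\tilde\psi_e'(2z)|$ for almost all $|z|\le2X$. Let $\hat F$ be (8) with $\hat\psi$ in place of $\tilde\psi$. Integrating gives
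$$\hat F(y)\le F(y)\le2\hat F(y/2)\qquad\text{whenever }\|y\|_\infty\le X. \tag{9}$$

Put $P=I+1$. Each $\hat\psi_e(z)$ is a sum of at most $P$ *forward* terms $w(z-c)^+$ and at most $P$ *backward* terms $w(-z-c)^+$, with $w\ge0$ and integers $c\ge0$. We view these terms as arcs parallel and opposite to $e$. Backward arcs occur only when the tail of $e$ lies in $\operatorname{supp}x$, since otherwise $\tilde\psi_e$ vanishes on $(-\infty,0]$.

**Lemma 7.** An integral $(U,\nu)$-optimal vector can be computed in time $(1+\operatorname{vol}U)^{1+o(1)}\operatorname{polylog}W$.

*Proof.* Delete all arcs with tail outside $U$. This does not change $J_\nu$ on nonnegative vectors supported on $U$. Start at $x=0$ and repeat the following.

Take $f_e=\phi_e(\nabla_e x)$. Use Fact A to find an integral $y$ maximizing $\hat F$ subject to $\operatorname{supp}y\subseteq U$ and $0\le x+y\le X\mathbf 1$. Replace $x$ by $x+y$.

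If $z\le x^*$ is $(U,\nu)$-optimal, then (9) gives
$$F(y)\ge\hat F(y)\ge\hat F\big((z-x)/2\big)\ge\tfrac12F(z-x).$$
So each iteration halves the error. The error starts at most $W^4$ and is a multiple of $2^{-O(\log W)}$. It is therefore zero after $O(\log W)$ iterations. ∎

### 4.3 Lowering the charge releases little mass

**Lemma 8.** Suppose $\operatorname{gap}(U,\bar\nu)=0$ and $0<\nu<\bar\nu$. Given an integral $(U,\nu)$-optimal $x$, we can find in time $k^{1+o(1)}\operatorname{polylog}W$ a flow tight at $x$ for which $\|r^+\|_1\le\bar\nu k$.

*Proof.* Minimize $\|r^+\|_1$ over tight flows. Since $\operatorname{supp}x\subseteq S^*$, this is a flow problem of size $O(k)$, and Fact A applies.

For $y\in[0,1]^V$ we have $|\nabla_e y|\le1$, so $F(y)=\min_{f\text{ tight}}r^\top y$. By the minimax theorem,
$$\min_{f\text{ tight}}\|r^+\|_1=\max_{y\in[0,1]^V}F(y).$$

Fix $y\in[0,1]^V$. Let $z$ be $(U,\bar\nu)$-optimal, and hence $(V,\bar\nu)$-optimal. Put
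$$x'=(x+y)\wedge x^*,\qquad z'=x'\wedge(z+\mathbf 1).$$
The vector $(x'-\mathbf 1)\vee z$ is supported on $U$, so its $J_\nu$-value is at most $J_\nu(x)$. Lemma 6(c), followed by Lemma 6(a) with $\alpha=1$, gives
$$F(y)\le J_\nu(x')-J_\nu(x)\le J_\nu(z')-J_\nu(z)=\big[J_{\bar\nu}(z')-J_{\bar\nu}(z)\big]+(\bar\nu-\nu)\,d^\top(z'-z).$$
The bracket is nonpositive, and $z'-z\le\mathbf 1_{S^*}$. Hence $F(y)\le\bar\nu k$. ∎

### 4.4 One block pivot

Fix a power of two $T=O(\log W)$ with $(3/4)^T<W^{-7}/2$.

**Lemma 9.** Suppose $\operatorname{gap}(U,\bar\nu)=0$ and $0<\nu<\bar\nu$. Put $\eta=\bar\nu/(4T)$. Given a positive $O(\log W)$-bit bound $B\ge\operatorname{gap}(U,\nu)$, we can find $U'\supseteq U$ with
$$\operatorname{gap}(U',\nu+\eta)\le\tfrac34B,\qquad \operatorname{vol}(U'\setminus U)=O(k\log^2W),$$
in time $(k+\operatorname{vol}U)^{1+o(1)}\operatorname{polylog}W$.

*Proof.* Compute $x$ by Lemma 7 and $f$ by Lemma 8. Put
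$$N=\min(B/\eta,X),\qquad H(y)=\frac{\hat F(Ny)}{\eta N},$$
$$K=\max\big\{2,\ \lceil\|r^+\|_1/\eta\rceil,\ |R|+\operatorname{vol}(\operatorname{supp}x)\big\}.$$
Then $K\le4Tk$, and $K$ is computed without knowing $k$.

Lemma 5 applies to $H$. A vertex with $r_v>0$ lies in $R$ or is the head of an arc with tail in $\operatorname{supp}x$. We take $A_0$ to be the backward arcs, and generate forward arcs on request. Let $U'$ be the union of $U$ with the set returned. The time and volume bounds follow.

Put $\gamma=\operatorname{gap}(U,\nu+\eta)$ and take $y$ from Lemma 6(d). Then $\eta\, d^\top y\le B$ and $y\le x^*$, so $y\in[0,N]^V$. By (9),
$$\hat F(y/2)-\eta\, d^\top(y/2)\ge\tfrac12\big(F(y)-\eta\, d^\top y\big)\ge\gamma/2 .$$
By Lemma 5 and (9), some $y'\in[0,N]^V$ supported on $U'$ satisfies
$$F(y')\ge\hat F(y')\ge\gamma/2-\eta N/8\ge\gamma/2-B/8 .$$
Hence $\operatorname{gap}(U',\nu)\le\frac98B-\gamma/2$.

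Let $\gamma'=\operatorname{gap}(U',\nu+\eta)$. The gap is nonincreasing in both arguments, so $\gamma'\le\gamma$ and $\gamma'\le\frac98B-\gamma/2$. Together these give $\gamma'\le\frac34B$. ∎

### 4.5 Proof of Theorem 1

We maintain a set $U$ and a power of two $\bar\nu$ with $\operatorname{gap}(U,\bar\nu)=0$. Initially $U=\emptyset$ and $\bar\nu$ is the least power of two that is at least $W$. Then $J_{\bar\nu}\le0$, so the invariant holds.

While $\bar\nu\ge W^{-3}$, run the following phase. Put $\eta=\bar\nu/(4T)$. For $i=0,\dots,T-1$, apply Lemma 9 with
$$\nu=\bar\nu/4+i\eta,\qquad B=(3/4)^iW^4,$$
and replace $U$ by $U'$. The bound $B$ is valid for $i=0$ by Lemma 6(c), and for later $i$ by Lemma 9. At the end of the phase,
$$\operatorname{gap}(U,\bar\nu/2)\le(3/4)^TW^4<\min(1,\bar\nu/2).$$
By integrality this gap is a multiple of $\min(1,\bar\nu/2)$, so it is zero. Now halve $\bar\nu$.

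There are $O(\log^2W)$ applications of Lemma 9 in all. So $\operatorname{vol}(U)=O(k\log^4W)$ throughout, and the total time is $k^{1+o(1)}\operatorname{polylog}W$.

Once $\bar\nu<W^{-3}$, compute an integral $(U,\bar\nu)$-optimal $z$. Then $z\le x^*$ and
$$J(z)\ge J_{\bar\nu}(z)\ge J_{\bar\nu}(x^*)\ge J(x^*)-\bar\nu kX>J(x^*)-1 .$$
Both $J(z)$ and $J(x^*)$ are integers. So $z$ maximizes $J$, and $z=x^*$.

By complementary slackness, the optimal flows are the flows tight at $x^*$ with $\operatorname{div}f\ge b$ and with equality on $S^*$. They use only arcs with tail in $S^*$, and $R\subseteq S^*$. One application of Fact A, of size $O(k)$, finds such a flow. ∎

## 5. Proofs of the corollaries

In each reduction we enlarge $W$ polynomially in the parameters as needed. This does not change the stated bounds.

### Proof of Corollary 2

Let $\mu=\|s\|_1$. Set $b_v=s_v-t_v$ and give every arc cost $1$. Add a vertex $z$ with $b_z=-\mu-1$. From each source $v$ add an *escape arc* to $z$, with capacity $s_v$ and cost $C=\lfloor\mu/\eta\rfloor+1$. This instance is feasible. Solve it by Theorem 1.

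An original vertex $v$ absorbs $s_v-\operatorname{div}f(v)\le t_v$. On $S^*$ this amount equals $t_v$. Outside $S^*$ it is nonnegative, because there is no outflow. So the saturated vertices have volume at most $\mu/\eta$ in $G$. They include $S^*$, since $z$ is never saturated. Thus $k=O(K)$.

Let $Z$ be the set reachable in the residual graph of $G$ from sources whose escape arcs carry flow. Suppose $Z$ contains an unsaturated vertex. A residual path to such a vertex with the fewest arcs has all its other vertices saturated. It therefore has at most $\mu/\eta<C$ arcs, each of cost at most $1$. Rerouting escape flow along it lowers the cost, a contradiction.

So every vertex of $Z$ is saturated. Arcs leaving $Z$ are full, arcs entering $Z$ are empty, and sources outside $Z$ are fully routed. Hence the flow in $G$ is maximum and $Z$ defines a minimum cut. A search finds $Z$ by inspecting $O(K)$ arcs. ∎

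### Proof of Corollary 3

For arc weights, put $\eta=\epsilon\lambda/k$. Place mass $3\lambda$ at $v_0$, set $t_v=\eta d_v$, and scale to integers. Corollary 2 applies with $K=O(k/\epsilon)$. The minimum cut value is
$$\min\Big\{3\lambda,\ \min_{L\ni v_0}\big[\partial(L)+\eta\operatorname{vol}(L)\big]\Big\}.$$
If it exceeds $(1+\epsilon)\lambda$, no set with $\partial(L)\le\lambda$ and $\operatorname{vol}(L)\le k$ contains $v_0$. Otherwise the minimum cut gives $L\ni v_0$ with $\partial(L)\le(1+\epsilon)\lambda$ and $\operatorname{vol}(L)\le2k/\epsilon$.

For vertex weights, split each $v$ into an arc $v_{\rm in}\to v_{\rm out}$ with the weight of $v$. Replace each arc $(u,v)$ by $u_{\rm out}\to v_{\rm in}$ with weight $3\lambda$. Apply the arc version at $(v_0)_{\rm out}$ with volume parameter $3k$.

A set $L$ of volume at most $k$ yields the set consisting of its out-copies and their out-neighbours. That set has volume at most $3k$ and cut weight $\partial(L)$. Conversely, a returned set $L'$ cuts no arc of weight $3\lambda$. So $L=\{v:v_{\rm out}\in L'\}$ has no larger boundary weight or volume than $L'$. ∎

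**The exact bound is almost optimal.** Suppose $k\ge2\lambda+4$. With unit weights, join $v_0$ to distinct vertices of a very large clique by $\lambda+1$ otherwise disjoint directed paths, each with $\lfloor k/4\rfloor$ arcs. The algorithm must answer that no set exists. Redirecting any one path arc to $v_0$ creates a set with boundary $\lambda$ and volume at most $k$. So a deterministic algorithm must read all $\Omega(k\lambda)$ path arcs.

### Proof of Corollary 4

Subtracting from $x$ its minimum on each component does not decrease $D$. On vectors so normalized, $D\to-\infty$ at infinity. Lemma 6(a) uses only convexity, so it holds for $D$. Thus $x^\circ$ exists and has a zero in each component.

The flow that sends $w_e|\nabla_e x^\circ|^{q-1}$ from the higher to the lower end of each edge has divergence $b$ on $\operatorname{supp}x^\circ$. Summing over superlevel sets bounds each edge flow by $kW\le W^2$. Hence $|\nabla_e x^\circ|\le W^{2(p-1)}$, and
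$$\|x^\circ\|_\infty<N:=\lceil W^{2p}\rceil .$$

Replace each edge by two opposite arcs. Give each the penalty that vanishes at $0$ and has derivative
$$\gamma_e(z)=w_e\min(z^+,N)^{q-1}.$$
The resulting concave objective $D_1$ agrees with $D$ on $[0,N]^V$. So $x^\circ$ also maximizes $D_1$.

Choose reciprocals of integers $\theta$ and $h$ such that $2\theta WN\le\epsilon$ and each $\gamma_e$ varies by at most $\theta$ on intervals of length $h$. For fixed $p$, both need only $O(\log(W/\epsilon))$ bits. On $[(j-1)h,jh]$ replace the derivative by $\theta\phi_e(j)$, where
$$\phi_e(j)=\lfloor\gamma_e((j-1)h)/\theta\rfloor .$$
The new derivative lies between $\gamma_e-2\theta$ and $\gamma_e$. Also replace $b$ by $b-2\theta d$, and call the resulting objective $D_2$.

The difference $D_1-D_2$ is nondecreasing in every coordinate, and lies between $0$ and $2\theta\, d^\top x$. As in Lemma 6(c), $D_1(x\wedge x^\circ)\ge D_1(x)$. Therefore $D_2(x\wedge x^\circ)\ge D_2(x)$. So $D_2$ has a least maximizer $x\le x^\circ$, and
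$$D(x)\ge D_2(x)\ge D_2(x^\circ)\ge D(x^\circ)-2\theta kN\ge D(x^\circ)-\epsilon .$$

Each sequence $\phi_e(j)$ is integral, nondecreasing, zero for $j\le1$, and constant for $j>N/h$. It is computable by integer root extraction, and it determines marginal costs $c_e(i)\ge1$ by binary search. So $D_2(hx)/(h\theta)$ is the dual objective of a feasible instance of (P). Its least maximizer has support volume at most $k$, and Theorem 1 applies.

For an SDDM matrix $Q$, use edge weights $-Q_{uv}$. To each vertex with positive row sum attach a pendant vertex $g$, with that sum as the edge weight and with $b_g=-\|b^+\|_1$. Every component receives such a vertex, because $Q$ is positive definite. Replacing $x$ by $(x-x_g\mathbf 1)^+$ does not decrease $D$, so $x^\circ$ vanishes on the pendant vertices. On such vectors, $D$ with $p=2$ equals $b^\top x-\frac12x^\top Qx$. ∎
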